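\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{url}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ll}{\mathbb L}
\newcommand{\V}{\mathbb V}
\newcommand{\Vla}{\mathbb V_\lambda}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Mmb}{\overline{\mathcal M}}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Xx}{\mathcal X}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Ee}{\mathcal E}
\newcommand{\BM}{H^{\mathrm{BM}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
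\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ad}{ad}

\title[$2$-adic automorphy of moduli spaces of curves]{$2$-adic automorphy of the cohomology of moduli spaces of curves of genus at most four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $g\le4$ and every $n$, the absolute Galois group of $\Q$ acts on the $2$-adic cohomology of $\Mmb_{g,n}$ through a pro-$2$ group. We deduce that the odd degree cohomology is $2$-adically automorphic of level one over a fixed biquadratic field. This includes the odd weight local systems on $\Mm_3$, where Teichm\"uller motives are expected to occur. We also show that the cohomology is determined by its filtered $\varphi$-module at $2$, and that its Selmer groups at all large positive and all non-positive twists have the ranks predicted by Bloch and Kato.
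\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper rests on a result of Markshaitis \cite{Mar}. He determined the Galois group $\Gg$ of the maximal pro-$2$ extension of $\Q$ that is unramified at all odd primes. It has two generators and a single relation, which says that complex conjugation has order two; see Theorem~\ref{thm-mar}. Its representations are therefore very easy to deform.

The Langlands correspondence predicts that the cohomology of the moduli space $\Mmb_{g,n}$ of stable curves is accounted for by automorphic representations of level one. Bergstr\"om and Faber \cite{BF} assume this prediction in small weight and combine it with the classification of Chenevier and Lannes \cite{ChLa} to compute the cohomology of $\Mmb_{3,n}$ for $n\le14$. For $g\le2$ the prediction is known for all $n$, because the moduli spaces are related to Shimura varieties. By work of Ta\"ibi \cite{Tai}, the local systems of even weight on $\Mm_3$ are also described by Siegel modular forms. No such description is available for the local systems of odd weight on $\Mm_3$, or in genus $4$. Point counts indicate that new motives appear there \cite{CFvdG}; they are called \emph{Teichm\"uller motives} in \cite{BF}. The unconditional results in \cite{CaLa,CLP,BCPS} concern few marked points or low degree, and do not reach these motives.

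Our results hold for every $n$ and in every degree. We prove that for $g\le4$ the Galois action on $H^k(\Mmb_{g,n}\otimes\Qb,\Q_2)$ factors through $\Gg$ (Theorem~\ref{thm-pro2}). We deduce a $2$-adic form of the Langlands prediction (Theorem~\ref{thm-main}). Namely, let $k$ be odd and let $N$ be the $k$th Betti number. Then, over the field $E=\Q(\sqrt{-7},\sqrt{-15})$ and modulo any power of $2$, the Frobenius polynomials of a Tate twist of $H^k$ form a system of Hecke eigenvalues for cusp forms of level one on $\GL_N$. We also find that $H^k$ is determined by its restriction to a decomposition group at $2$, and we obtain Jannsen's vanishing conjecture at $2$ and cases of the Bloch--Kato conjecture on Selmer ranks (Theorem~\ref{thm-selmer}). We do not prove automorphy in the classical sense, and the conjecture assumed in \cite{BF} remains open.

The main step is a criterion, valid for every genus and every prime $\ell$, that reduces the problem to curves with at most $(\ell-1)g(g+1)/2$ points (Theorem~\ref{thm-crit}). For $\ell=2$ and $g=4$ this means ten points, and ten points on a canonical curve impose independent conditions on cubics. In genus one, Theorem~\ref{thm-pro2} goes back to Serre and Tate \cite{Ser,Tat}, and reduction to small weights is familiar for arithmetic groups \cite{AS}. Our use of the diagonal is adapted from \cite{BS,Tot,CaLa,CLP}; the new difficulty is that we need it with $\F_\ell$-coefficients, on stacks whose stabilizers have order divisible by $\ell$. The passage to automorphic forms uses the infinite fern of Gouv\^ea--Mazur and Chenevier \cite{GM,Che11}, in the form due to Hernandez and Schraen \cite{HS}, and two theorems of Newton and Thorne \cite{NT21,NT23}. For related results on two-dimensional representations, see \cite{Bel,OAI}.

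\section{A result of Markshaitis}

Let $\Gg$ be as above, and let $c\in\Gg$ be a complex conjugation. We write $\Ll=\Q_2(-1)$, and $F_v$ for a geometric Frobenius element at a place $v$. The following is the result of \cite{Mar}; see also \cite{Bel}.

\begin{thm}\label{thm-mar}
As a pro-$2$ group, $\Gg$ has a presentation $\langle c,\gamma\mid c^2=1\rangle$.
\end{thm}

Throughout, $L\subset\Qb_2$ is a finite extension of $\Q_2$, with ring of integers $O$ and uniformizer $\varpi$. Representations over $L$ are continuous and finite-dimensional.

\begin{lem}\label{lem-G}
An inertia group at $2$ surjects onto $\Gg$, and $\Gg$ is topologically generated by $c$ and $F_3$. For every representation $V$ of $\Gg$ over $L$, we have $H^2(\Z[1/2],V)=0$.
\end{lem}

\begin{proof}
The Frattini quotient of $\Gg$ is $\Gal(\Q(\mu_8)/\Q)$, which gives the first sentence. The ring $\Z[i][1/2]$ has trivial Picard group and trivial Brauer group, so $H^2(\Z[i][1/2],\F_2)=0$. Every finite quotient of a stable lattice in $V$ is an iterated extension of copies of $\F_2$. Hence $H^2(\Z[i][1/2],V)=0$, and $H^2(\Z[1/2],V)$ injects into this group.
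\end{proof}

\begin{dfn}
Let $w$ be odd. A representation $V$ is \emph{symplectic of weight $w$} if it has a non-degenerate, alternating, equivariant pairing with values in $\Ll^w\otimes L$.
\end{dfn}

\begin{prop}\label{prop-family}
Let $V$ and $V_0$ be symplectic representations of $\Gg$ of the same dimension $N=2m$ and the same odd weight $w$. After enlarging $L$, there are a power series ring $A$ over $O$ and a continuous homomorphism $\rho\colon\Gg\to\GSp_N(A)$ with multiplier $\Ll^w$ such that $V$ and $V_0$ are both specializations of $\rho$ along $O$-algebra homomorphisms $A\to O$.
\end{prop}

\begin{proof}
Let $\nu\colon\Gg\to\Z_2^\times$ be the character of $\Ll^w$. Consider the smooth $O$-scheme of pairs $(B,u)$, with $B$ a symmetric $m\times m$ matrix and $u\in\Sp_N$. Let $A$ be its completed local ring at the point $(0,1)$ of the special fibre, and put
\[
\rho(c)=\begin{pmatrix}1&B\\0&-1\end{pmatrix},\qquad
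\rho(\gamma)=\begin{pmatrix}1&0\\0&\nu(\gamma)\end{pmatrix}u.
\]
Both matrices reduce to the identity, so they lie in a pro-$2$ group. Since $\rho(c)^2=1$, Theorem~\ref{thm-mar} shows that $\rho$ is well defined. It remains to see that $V$ is a specialization; the same argument will apply to $V_0$.

Choose a stable lattice $\Lambda\subset V$ that is maximal among those with $\Lambda\subset\Lambda^\vee$. Let $a\geq 0$ be minimal with $\varpi^a\Lambda^\vee\subset\Lambda$. Then $a\le1$, since otherwise $\Lambda+\varpi^{a-1}\Lambda^\vee$ would contradict maximality. After adjoining $\sqrt\varpi$, the stable lattice $\Lambda+\sqrt\varpi\,\Lambda^\vee$ is self-dual. So we may assume that $\Gg$ maps to $\GSp_N(O)$.

The residual image is a $2$-group, and we may choose the symplectic basis so that it is upper unitriangular. Adjoin $t$ with $t^{N+1}=\varpi$ and conjugate by the diagonal matrix with entries $t^m,\dots,t,t^{-1},\dots,t^{-m}$. The image is still integral, and its reduction is now trivial.

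Finally, $\nu(c)=-1$, so the fixed space of $c$ is Lagrangian. An element of $\Sp_N(O)$ moves it to the standard Lagrangian, and the reduction stays trivial. Then $c$ and $\gamma$ act by matrices of the displayed form, with $(B,u)$ reducing to $(0,1)$.
\end{proof}

\section{Galois representations and cohomology}\label{sec-gal}

Let $\ell$ be any prime. Fix a closed subgroup $S\subset\Gal(\Qb/\Q(\mu_\ell))$ of pro-order prime to $\ell$, with fixed field $K$. Then $K$ contains $\mu_{\ell^\infty}$, so we may ignore Tate twists. Every discrete $\F_\ell[S]$-module has a canonical decomposition
\[
M=M^S\oplus M^\sharp .
\]
The functor $M\mapsto M^\sharp$ is exact, and on finite modules it commutes with duality.

In this section and the next, a \emph{stack} is the quotient of a variety over $K$ by a linear algebraic group. Cohomology is taken after base change to $\Qb$, with coefficients in $\F_\ell$ unless others are shown. It is always the cohomology of the stack, not that of a coarse space. Chow groups and Borel--Moore homology $\BM$ are defined as in \cite{EG}.

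\begin{dfn}
A stack $\Xx$ is \emph{inert} if $\BM_*(\Xx)^\sharp=0$.
\end{dfn}

For a smooth stack this means that $S$ acts trivially on $H^*(\Xx)$. For a variety it means that $S$ acts trivially on $H^*_c(\Xx)$.

\begin{lem}\label{lem-inert}
\leavevmode
\begin{enumerate}
\item Let $\mathcal Z\subset\Xx$ be closed. If two of $\Xx$, $\mathcal Z$ and $\Xx\setminus\mathcal Z$ are inert, so is the third.
\item Products of inert stacks are inert. So are affine bundles and projectivized vector bundles over inert stacks.
\item If a variety $\Sigma$ is inert, so is its ordered configuration space $\Conf_j(\Sigma)$.
\item If a linear algebraic group $G$ acts on a smooth variety $W$, and $G$ and $W$ are inert as varieties, then $[W/G]$ is inert.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from the usual exact sequence and the K\"unneth and bundle formulas. For (3), stratify $\Sigma^j$ by copies of $\Conf_i(\Sigma)$ with $i\le j$ and use induction. For (4), use the spectral sequence $H^q(G^p\times W)\Rightarrow H^{p+q}([W/G])$.
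\end{proof}

By the Bruhat decomposition, $G$ is inert if its identity component has a split maximal torus and each of its geometric components has a $K$-point. This includes constant finite groups.

The next notion is a weak form of the Chow--K\"unneth generation property of \cite{Tot,CaLa}. Unlike inertness, it passes to open substacks.

\begin{dfn}
A stack $\Xx$ \emph{has inert cycles} if, for every stack $\mathcal T$, the image of the cycle class map for $(\Xx\times\mathcal T)\otimes\Qb$ lies in $\BM_*(\Xx)^S\otimes\BM_*(\mathcal T)$.
\end{dfn}

\begin{lem}\label{lem-cycles}
An inert stack has inert cycles. If $\Xx$ has inert cycles, then so do its open substacks and the vector bundles over it. If $\mathcal Z\subset\Xx$ is closed and inert, and $\Xx\setminus\mathcal Z$ has inert cycles, then $\Xx$ has inert cycles.
\end{lem}

\begin{proof}
The first statement is clear. The second holds because pullback to an open substack, or to a vector bundle, is surjective on Chow groups. The third holds because $\BM_*(\Xx)^\sharp\to\BM_*(\Xx\setminus\mathcal Z)^\sharp$ is an isomorphism.
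\end{proof}

\begin{prop}\label{prop-diag}
Let a finite group $H$ act on a smooth quasi-projective variety $Y$ of pure dimension $d$, and put $\Yy=[Y/H]$. Assume that
\begin{enumerate}
\item[(a)] $R\Gamma_c(Y)^\sharp\to R\Gamma(Y)^\sharp$ is a quasi-isomorphism;
\item[(b)] $R\Gamma_c(Y)^\sharp$ is a perfect complex of $\F_\ell[H]$-modules;
\item[(c)] $\Yy$ has inert cycles.
\end{enumerate}
Then $\Yy$ is inert.
\end{prop}

\begin{proof}
Represent $R\Gamma(Y)^\sharp$ by a bounded complex $B$ of finitely generated projective $\F_\ell[H]$-modules. Such modules are also injective, so $H^*(\Yy)^\sharp=H^*(B^H)$. Likewise, the cohomology of $H$ or of $H\times H$ with values in $B\otimes B$ is computed by taking invariants.

Under Poincar\'e duality, the class of the diagonal in $H^{2d}([Y\times Y/H])$ is the natural map $R\Gamma_c(Y)\to R\Gamma(Y)$. By (a), its component in $B\otimes B$ is represented by an $H$-equivariant homotopy equivalence $\delta\colon B^\vee[-2d]\to B$.

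The diagonal morphism of $\Yy$ is the composite
\[
\Yy\longrightarrow[Y\times Y/H]\longrightarrow\Yy\times\Yy
\]
of a closed immersion and a finite \'etale map. Let $\Delta$ be the pushforward of the fundamental class of $\Yy$. Pushforward along the second map is corestriction from $H$ to $H\times H$. So the component of $\Delta$ in $H^*(\Yy)^\sharp\otimes H^*(\Yy)^\sharp$ is represented by $\sum_{h\in H}h\circ\delta$, that is, by
\[
(B^H)^\vee[-2d]=(B^\vee)_H[-2d]\xrightarrow{\ \delta\ }B_H\xrightarrow{\ \sum h\ }B^H .
\]
The norm map is an isomorphism on projective modules, so this composite is a quasi-isomorphism. On the other hand, $\Delta$ is algebraic, so by (c) the composite is zero on cohomology. Therefore $H^*(\Yy)^\sharp=0$.
\end{proof}

\section{Moduli spaces}

\subsection{Level structures}
We write $\Mm_1$ for $\Mm_{1,1}$ and $\Mmb_1$ for $\Mmb_{1,1}$. Let $\Mm_{g,n}[\ell^r]$ be the moduli stack over $K$ of pointed curves with a symplectic level $\ell^r$ structure; in genus $0$ this is just $\Mm_{0,n}$. For $g\ge1$ we consider the statement
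\begin{equation}\tag*{$(\mathrm I_g)$}
\Mm_g[\ell]\text{ is inert.}
\end{equation}
For a product $\mathcal P=\prod_v\Mm_{g(v),n(v)}$, put $\mathcal P[\ell]=\prod_v\Mm_{g(v),n(v)}[\ell]$. An $\F_\ell$-local system on $\mathcal P$ will be called \emph{admissible} if its pullback to $\mathcal P[\ell]$ is an iterated extension of constant sheaves. Equivalently, the monodromy group of this pullback over $K$ is an $\ell$-group.

\begin{lem}\label{lem-adm}
Assume $(\mathrm I_{g(v)})$ for every $v$ with $g(v)\ge1$. Let a finite group $G$ act on $\mathcal P$, and let $\Ww$ be a local system on $[\mathcal P/G]$ whose pullback to $\mathcal P$ is admissible. Then $H^*([\mathcal P/G],\Ww)^\sharp=0$.
\end{lem}

\begin{proof}
The space $\Mm_{0,n}=\Conf_{n-3}(\Pp^1\setminus\{0,1,\infty\})$ is inert. For $h\ge1$, the higher direct images of $\F_\ell$ under $\Mm_{h,n+1}[\ell]\to\Mm_{h,n}[\ell]$ are iterated extensions of constant sheaves. So $(\mathrm I_h)$ implies that every $\Mm_{h,n}[\ell]$ is inert. Hence $\mathcal P[\ell]$ is inert and $H^*(\mathcal P[\ell],\Ww)^\sharp=0$. Now apply the Hochschild--Serre spectral sequence twice.
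\end{proof}

Fix $g\ge1$ and put
\[
X=\Mm_g[\ell^2],\qquad H=\Sp_{2g}(\Z/\ell^2).
\]
Since $\ell^2\ge3$, the space $X$ is a smooth quasi-projective variety, and $\Mm_g=[X/H]$.

\subsection{Curves with automorphisms}

\begin{lem}\label{lem-fixed}
Assume $(\mathrm I_h)$ for $1\le h<g$. Then the fixed locus $X^Q$ is inert for every non-trivial $\ell$-subgroup $Q\subset H$. Moreover, $R\Gamma_c(X)^\sharp$ is a perfect complex of $\F_\ell[H]$-modules.
\end{lem}

\begin{proof}
A point of $X^Q$ is a curve $C$ with a level structure and a faithful action of $Q$ that induces the given action on the level structure. The quotient $C/Q$ has genus $h<g$ and $m$ branch points, with $2h-2+m>0$. The locus with given $(h,m)$ is open and closed in the smooth variety $X^Q$, and it is finite \'etale over $[\Mm_{h,m}/\mathbb S_m]$. By Lemma~\ref{lem-adm}, it suffices to show that the monodromy of this cover over $\Mm_{h,m}[\ell]$ is an $\ell$-group.

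Let $\Pi$ be the maximal pro-$\ell$ quotient of the geometric fundamental group of the punctured quotient curve. A point in the fibre is given, up to conjugation, by a surjection $\Pi\to Q$ and a basis of $H_1(C,\Z/\ell^2)$. The latter group is a quotient of the abelianization of the kernel of the surjection. If $g=1$, one also records which branch point lies under the origin. So the monodromy over $\Mm_{h,m}[\ell]$ factors through its image in $\Out(\Pi)$. This image acts unipotently on $H_1(\Pi,\F_\ell)$, and the kernel of $\Aut(\Pi)\to\GL(H_1(\Pi,\F_\ell))$ is pro-$\ell$. Hence the image is pro-$\ell$, as required.

Let $P\subset H$ be a Sylow $\ell$-subgroup, and let $X'$ be the union of the $X^Q$ with $1\ne Q\subset P$. These closed subsets form a family that is stable under intersection, so $X'$ is inert. Thus $R\Gamma_c(X)^\sharp$ is a direct summand of $R\Gamma_c(X\setminus X')$. Since $P$ acts freely on $X\setminus X'$, this complex is perfect over $\F_\ell[P]$; see \cite[Proposition~3.5]{DL}. A bounded complex of $\F_\ell[H]$-modules that is perfect over a Sylow subgroup is perfect.
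\end{proof}

\subsection{The boundary}
The strata of $\Mmb_{g,n}$ are the stacks $\Mm_\Gamma=[\mathcal P_\Gamma/\Aut\Gamma]$, where $\Gamma$ is a stable graph and $\mathcal P_\Gamma=\prod_{v\in\Gamma}\Mm_{g(v),n(v)}$.

\begin{lem}\label{lem-boundary}
Assume $(\mathrm I_h)$ for $1\le h<g$. Then $H^*_c(X)^\sharp\to H^*(X)^\sharp$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\Ww$ be the direct image of $\F_\ell$ under $X\to\Mm_g$. It is a self-dual local system. Let $j\colon\Mm_g\to\Mmb_g$ and $i_\Gamma\colon\Mm_\Gamma\to\Mmb_g$ be the inclusions. The map $R\Gamma_c(X)\to R\Gamma(X)$ is the restriction map
\[
R\Gamma(\Mmb_g,j_!\Ww)\longrightarrow R\Gamma(\Mm_g,\Ww).
\]
Its fibre is an iterated extension of the complexes $R\Gamma(\Mm_\Gamma,i_\Gamma^!j_!\Ww)$ for the boundary strata. Every vertex of such a graph has genus less than $g$. The cohomology sheaves of $i_\Gamma^!j_!\Ww$ are dual to the local systems $i_\Gamma^*R^qj_*\Ww$. By Lemma~\ref{lem-adm}, it suffices to show that these are admissible on $\mathcal P_\Gamma$.

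Let $p\colon T\to\mathcal P_\Gamma[\ell]$ be the torus bundle of non-zero smoothing parameters at the nodes. The boundary has normal crossings, so a local system on $\Mm_g$ specializes to one on $T$. The pullback of $i_\Gamma^*R^qj_*\Ww$ to $\mathcal P_\Gamma[\ell]$ is $R^qp_*$ of the specialization of $\Ww$.

By Picard--Lefschetz theory, the specialization of $H^1(C,\F_\ell)$ has a filtration with graded pieces $H^1(\Gamma)$, $\bigoplus_vH^1(C_v)$ and $H_1(\Gamma)$, where the $C_v$ are the normalized components. All three are constant on $T$. So $\pi_1(T)$ maps to an $\ell$-subgroup of $\Sp_{2g}(\F_\ell)$, and hence to an $\ell$-subgroup of $H$. The specialization of $\Ww$ is therefore an iterated extension of constant sheaves. Since each $R^qp_*\F_\ell$ is constant, the lemma follows.
\end{proof}

\subsection{Reduction to small weights}
Let $\lambda=(\lambda_1\ge\dots\ge\lambda_g\ge0)$ be a dominant weight of $\Sp_{2g}$, and put $\lambda_{g+1}=0$. It is \emph{restricted} if $\lambda_i-\lambda_{i+1}<\ell$ for all $i$. In that case
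\[
|\lambda|:=\lambda_1+\dots+\lambda_g\le(\ell-1)g(g+1)/2 .
\]
Let $a_1,\dots,a_r$ be the lengths of the columns of $\lambda$, and let $\mathcal C\to\Mm_g$ be the universal curve. Using relative symmetric powers, put
\[
\Yy_\lambda=\Sym^{a_1}\mathcal C\times_{\Mm_g}\dots\times_{\Mm_g}\Sym^{a_r}\mathcal C .
\]
The morphism $f\colon\Yy_\lambda\to\Mm_g$ is representable, smooth and projective.

\begin{thm}\label{thm-crit}
Assume $(\mathrm I_h)$ for $1\le h<g$. If $\Yy_\lambda$ has inert cycles for every restricted $\lambda$, then $(\mathrm I_g)$ holds.
\end{thm}

\begin{proof}
Let $L_\mu$ be the simple module of highest weight $\mu$ for the algebraic group $\Sp_{2g}$ over $\F_\ell$. We use the same symbol for the associated local system on $\Mm_g$. By Steinberg's theorems \cite{Ste}, the simple modules of the finite group $\Sp_{2g}(\F_\ell)$ are the $L_\mu$ with $\mu$ restricted. Furthermore, if $\mu=\sum\ell^i\mu_i$ with all $\mu_i$ restricted, then $L_\mu\cong\bigotimes L_{\mu_i}$ as modules for the finite group. By induction on $|\mu|$, it follows that for $\mu$ not restricted, every composition factor $L_\nu$ of this module has $|\nu|<|\mu|$.

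Write $\nu\prec\lambda$ if $|\nu|<|\lambda|$, or if $|\nu|=|\lambda|$ and $\nu$ is strictly smaller in the dominance order. Let $\lambda$ be restricted. By Macdonald \cite{Mac}, the integral cohomology of $\Sym^aC$ is torsion-free, and rationally it is the sum, over $b\le a$, of $a-b+1$ copies of $\wedge^bH^1(C)$. The representation $\bigotimes_i\wedge^{a_i}H^1(C)$ has highest weight $\lambda$, with multiplicity one. We conclude:
\begin{itemize}
\item[$(*)$] Among the composition factors of $\bigoplus_qR^qf_*\F_\ell$, the local system $L_\lambda$ occurs exactly once. All others are of the form $L_\nu$ with $\nu$ restricted and $\nu\prec\lambda$.
\end{itemize}

Put $Y=\Yy_\lambda\times_{\Mm_g}X$. The local systems $L_\nu$ are constant on $X$. So $R\Gamma_c(Y)^\sharp$ is an iterated extension of shifts of the complexes $R\Gamma_c(X)^\sharp\otimes L_\nu$, and the same holds compatibly without supports. Lemmas~\ref{lem-boundary} and~\ref{lem-fixed} now give hypotheses (a) and (b) of Proposition~\ref{prop-diag}. Hence $\Yy_\lambda=[Y/H]$ is inert.

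We prove that $H^*(\Mm_g,L_\lambda)^\sharp=0$ for restricted $\lambda$ by induction along $\prec$. Apply $\sharp$ to the Leray spectral sequence of $f$. By $(*)$ and the induction hypothesis, only one row of the second page can be non-zero, and that row is $H^*(\Mm_g,L_\lambda)^\sharp$. The abutment is zero, so the row is zero.

Every composition factor of the direct image of $\F_\ell$ under $\Mm_g[\ell]\to\Mm_g$ is some $L_\lambda$ with $\lambda$ restricted. This proves $(\mathrm I_g)$.
\end{proof}

\subsection{The cases $\Mm_3$ and $\Mm_4$}

\begin{prop}\label{prop-g4}
For $\ell=2$, the statement $(\mathrm I_g)$ holds for $1\le g\le4$.
\end{prop}

\begin{proof}
We use induction on $g$. If $g\le2$, then $X=X^{\{\pm1\}}$ is inert by Lemma~\ref{lem-fixed}, and hence so is its quotient $\Mm_g[2]$.

Let $g$ be $3$ or $4$, and let $\lambda$ be restricted. Then $m=|\lambda|$ is at most $6$, respectively $10$. By Theorem~\ref{thm-crit}, it suffices to show that $\Yy_\lambda$ has inert cycles. The hyperelliptic locus is $[X^{\{\pm1\}}/H]$. The part of $\Yy_\lambda$ above it is smooth, and it is inert by Lemma~\ref{lem-fixed}, $(*)$ and the Leray spectral sequence. By Lemma~\ref{lem-cycles}, we are left with the part $\Yy_\lambda^\circ$ above the non-hyperelliptic curves.

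\emph{Equations.} For $g=3$, put $G=\GL_3$. The non-hyperelliptic locus is $[U/G]$, where $U$ is the open set of smooth forms in the space of ternary quartics. For $g=4$, put $G=\GL_4\times\mathbb G_m$. The locus is $[U/G]$, where $U$ consists of pairs $(q,\phi)$ that define a smooth curve in $\Pp^3$. Here $q$ is a quadratic form, necessarily of rank at least $3$, and $\phi$ is a cubic form modulo $q$. Indeed, by the residue formula for differentials, a point of $U$ amounts to a curve, a basis of $H^0(C,\omega_C)$ and, for $g=4$, an equation of the quadric containing it.

Let $\Sigma$ denote $\Pp^2$, respectively the smooth locus of the quadric $q=0$. The curve lies in $\Sigma$, since a smooth complete intersection cannot pass through the vertex of a cone. By taking partial sums, we identify the fibre of $\Yy_\lambda$ over $C$ with the space of chains
\[
D_1\subset\dots\subset D_r\subset C,\qquad \deg D_i=a_1+\dots+a_i .
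\]
Let $W$ be the variety of chains of curvilinear subschemes of $\Sigma$ with these lengths. For $g=4$, a point of $W$ includes the form $q$.

The line bundle $\omega_C^4(-D_r)$ for $g=3$ has degree $16-m>4$, and the line bundle $\omega_C^3(-D_r)$ for $g=4$ has degree $18-m>6$. So they have no $H^1$. As $C$ is projectively normal, $D_r$ imposes independent conditions on quartics, respectively on cubics modulo $q$. Let $W^\circ\subset W$ be the open set where the conditions are independent. The forms that vanish on $D_r$ make up a $G$-equivariant vector bundle over $W^\circ$, and $\Yy_\lambda^\circ$ is an open substack of its quotient by $G$. By Lemma~\ref{lem-cycles}, it suffices to show that $[W/G]$ is inert.

\emph{The stack $[W/G]$.} For $g=4$, first stratify by the rank of $q$. On each stratum we may fix a split form $q$ and replace $G$ by its stabilizer, which is the group of similitudes of $q$. This group is inert, and so is $\GL_3$. The surface $\Sigma$ is now $\Pp^2$, or $\Pp^1\times\Pp^1$, or a line bundle over $\Pp^1$. In each case it is inert.

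Next, stratify by the number $j$ of points in the support of $D_r$ and by the lengths of the $D_i$ at these points. Given these lengths, $D_r$ determines the chain. The curvilinear subschemes of a given length $e\ge2$ that are supported at a single point form an iterated affine bundle over the projectivized tangent bundle of $\Sigma$. So, after ordering the support, each stratum is obtained from $\Conf_j(\Sigma)$ by forming projectivized vector bundles and affine bundles. The corresponding stratum of $[W/G]$ is the quotient of this smooth variety by the product of an inert group and some symmetric groups. It is inert by Lemma~\ref{lem-inert}, and therefore $[W/G]$ is inert.
\end{proof}

\section{The cohomology of $\Mmb_{g,n}$ for $g\le4$}

From now on $\ell=2$, and $\Vla$ is the usual symplectic $\Q_2$-local system on $\Mm_g$, of weight $|\lambda|$.

\begin{thm}\label{thm-pro2}
Let $g\le4$. For all $n$, $k$ and $\lambda$, the group $\Gal(\Qb/\Q)$ acts through a pro-$2$ quotient on $H^k(\Mmb_{g,n}\otimes\Qb,\Z_2)$ and on $H^k(\Mm_{g,n}\otimes\Qb,\Z_2)$. It acts through $\Gg$ on the corresponding groups with coefficients in $\Q_2$ and, for $g\geq 1$, on $H^k(\Mm_g\otimes\Qb,\Vla)$ and $H^k_c(\Mm_g\otimes\Qb,\Vla)$.
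\end{thm}

\begin{proof}
Let $S$ be a Sylow pro-$p$ subgroup of $\Gal(\Qb/\Q)$ for an odd prime $p$. By Proposition~\ref{prop-g4} and Lemma~\ref{lem-adm}, all strata $\Mm_\Gamma$ of $\Mmb_{g,n}$ are inert. Hence $\Mmb_{g,n}$ is inert. By d\'evissage, $S$ acts trivially on the cohomology of $\Mmb_{g,n}$ and $\Mm_{g,n}$ with coefficients in $\Z/2^r$, and so with coefficients in $\Z_2$. The same argument applies to $\Vla$, which has a lattice with admissible reduction. Compact supports follow by duality. Since $S$ was arbitrary, all the Galois images are pro-$2$ groups.

Finally, $\Mmb_{g,n}$ is smooth and proper over $\Z$, its boundary is a relative normal crossings divisor, and $\Vla$ is lisse and tame over $\Z[1/2]$. So the representations over $\Q_2$ are unramified at all odd primes.
\end{proof}

We write $H^1_f$ for the Selmer groups of Bloch and Kato \cite{BK}.

\begin{thm}\label{thm-selmer}
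Let $g\le4$ and $k\ge1$, and put $V=H^k(\Mmb_{g,n}\otimes\Qb,\Q_2)$.
\begin{enumerate}
\item The Galois image in $\GL(V)$ equals the image of an inertia group at $2$, and it is topologically generated by $c$ and $F_3$. In particular, $V$ is determined among the representations of $\Gg$ by its filtered $\varphi$-module at $2$.
\item For every integer $j$, we have $H^2(\Z[1/2],V(j))=0$.
\item For $j\le0$, we have $H^1_f(\Q,V(j))=0$. For $j\ge k+1$, we have
\[
\dim H^1_f(\Q,V(j))=\dim V(j)^{c=-1}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Parts (1) and (2) follow from Theorem~\ref{thm-pro2} and Lemma~\ref{lem-G}, since $V$ is crystalline at $2$ (see \cite[Section~3]{BF}).

By Poincar\'e duality and hard Lefschetz, $V(j)^\vee(1)\cong V(k+1-j)$. Let $j\le0$. Then $\mathrm{Fil}^0$ is all of $D_{\mathrm{dR}}(V(j))$, so
\[
\dim H^1_f(\Q_2,V(j))=\dim H^0(\Q_2,V(j)).
\]
By (1), the right-hand side equals $\dim H^0(\Q,V(j))$, which is zero by purity. So $H^1_f(\Q,V(j))$ consists of the classes in $H^1(\Z[1/2],V(j))$ that are trivial at $2$. By Poitou--Tate duality, it is dual to a subspace of $H^2(\Z[1/2],V(k+1-j))=0$.

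For $j\ge k+1$, local duality now shows that the Selmer condition at $2$ is empty. The formula follows from (2) and the global Euler characteristic formula.
\end{proof}

\begin{rmk}
Part (2) contains the vanishing conjectured by Jannsen \cite{Jan}, for these spaces and the prime $2$. The Bloch--Kato conjecture equates the dimensions in (3) with the order of vanishing of $L(V,s)$ at $s=k+1-j$. For $j\le0$ the Euler product converges absolutely there, so (3) proves this equality. For $j\ge k+1$, the dimension in (3) is the order that the conjectural functional equation would force.
\end{rmk}

\section{The infinite fern}

The density argument in this section is due to Hernandez and Schraen \cite{HS}, building on \cite{Che11,HMS}. We carry it out for a definite unitary group, because we need to keep track of the level and of a given point.

\subsection{Automorphic representations of level one}
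Put $E=\Q(\sqrt{-7},\sqrt{-15})$ and $F=\Q(\sqrt{105})$. The CM extension $E/F$ is unramified at all finite places, and $2$ splits completely in $E$. Above each of the two $2$-adic places $v$ of $F$ we fix a place of $E$, also called $v$. Fix an isomorphism $\Qb_2\cong\mathbb C$ and an even integer $N\geq 2$.

Let $\Pi_N$ be the set of regular algebraic, conjugate self-dual, cuspidal automorphic representations of $\GL_N$ over $E$ that are unramified at \emph{all} finite places. Each $\pi\in\Pi_N$ has a Galois representation $r_\pi$ over $\Qb_2$ with
\begin{equation}\label{eq-pol}
r_\pi^c\cong r_\pi^\vee\otimes\Ll^{N-1}.
\end{equation}
It is unramified outside $2$, and crystalline with distinct Hodge--Tate weights above $2$. For a place $u\nmid2$ of $E$, the polynomial $\det(T-r_\pi(F_u))$ is the Hecke polynomial of $\pi$ at $u$. For $\pi_1,\dots,\pi_t\in\Pi_N$, let $\mathbb T(\pi_1,\dots,\pi_t)\subset\Qb_2^{\,t}$ be the Hecke algebra, that is, the $O$-algebra generated by the coefficients of these polynomials.

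\begin{dfn}\label{dfn-aut}
An $N$-dimensional representation of $\Gal(\Qb/\Q)$ over $L$ is \emph{$2$-adically automorphic of level one over $E$} if some Tate twist $V$ of it has the following property. For every $r\ge1$, there are $\pi_1,\dots,\pi_t\in\Pi_N$ and an $O$-algebra homomorphism
\[
\mathbb T(\pi_1,\dots,\pi_t)\longrightarrow O/2^r
\]
that sends the Hecke polynomial at $u$ to $\det(T-F_u\mid V)$ for all $u\nmid2$.
\end{dfn}

Consider $N$-dimensional determinants, in the sense of \cite{Che14}, of the Galois group of the maximal extension of $E$ unramified outside $2$. Let $R$ be the universal deformation ring over $O$ for those that are residually trivial and satisfy \eqref{eq-pol}. It is a complete noetherian local ring. Each $\pi\in\Pi_N$ with $r_\pi$ residually unipotent gives a point $x_\pi\colon R\to\Qb_2$.

\begin{dfn}
A point $x=x_\pi$ is \emph{good} if the following hold.
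\begin{enumerate}
\item The powers of those matrices $r_\pi(h)$, with $h\in\Gal(\Qb/E(\mu_{2^\infty}))$, that have $N$ distinct eigenvalues span the full matrix algebra.
\item At both places $v$, the eigenvalues $\alpha_1,\dots,\alpha_N$ of the crystalline Frobenius satisfy $\alpha_i/\alpha_j\notin\{1,2\}$ for $i\ne j$.
\end{enumerate}
\end{dfn}

Condition (1) is Zariski open, since it can be expressed by the non-vanishing of finitely many discriminants and of a determinant of traces. It implies that $r_\pi$ is irreducible. It also implies that the image of $\Gal(\Qb/E(\mu_{2^\infty}))$ is \emph{enormous} in the sense of \cite{NT23}, because the eigenprojectors of its regular semisimple elements span the matrix algebra. So we have the following case of \cite[Theorem~A]{NT23}.

\begin{thm}[Newton--Thorne]\label{thm-NT}
If $x_\pi$ is good, then $H^1_f(F,\ad r_\pi)=0$.
\end{thm}

\subsection{Refinements}
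Let $D$ be an $N$-dimensional vector space with a basis, and with a complete flag $D=D^1\supset D^2\supset\dots\supset D^{N+1}=0$. Let $\mathfrak b$ be the space of endomorphisms that preserve this flag. An ordering $w$ of the basis gives a second flag, in which $D^w_i$ is spanned by the first $i$ vectors. Let $\mathfrak t_w\subset\mathfrak b$ consist of the endomorphisms that also preserve the second flag and, for every $i$, act by the same scalar on $D^w_i/D^w_{i-1}$ and on $D^i/D^{i+1}$. The next lemma is from \cite[Sections~2 and~3]{HS}.

\begin{lem}\label{lem-flags}
The subspaces $\mathfrak t_w$ of dimension $N$ span $\mathfrak b$.
\end{lem}

\begin{proof}
Order the basis as $e_1,\dots,e_N$ so that $D_i=\langle e_1,\dots,e_i\rangle$ is a complement to $D^{i+1}$ for every $i$. Let $f_i$ span $D_i\cap D^i$. For $j\le i$, let $w=w_{ij}$ be the ordering obtained by moving $e_j$ to position $i$. Let $\xi_{ij}$ be the linear form that vanishes on $D^w_{i-1}\oplus D^{i+1}$ and takes the value $1$ on $e_j$. The endomorphism $f_i\otimes\xi_{ij}$ preserves both flags, and it acts by zero on all graded pieces except the $i$th ones. Comparing traces shows that it lies in $\mathfrak t_w$. For fixed $i$, the forms $\xi_{ij}$ are a basis of $(D/D^{i+1})^\vee$. So these endomorphisms are a basis of $\mathfrak b$.

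It remains to compute $\dim\mathfrak t_w$. Choose a basis $b_1,\dots,b_N$ and a permutation $\sigma$ with $D^w_k=\langle b_a:a\le k\rangle$ and $D^k=\langle b_a:\sigma(a)\ge k\rangle$. Then $\dim\mathfrak t_w$ is the number of cycles of $\sigma$ plus its number of inversions. Since $D^w_k\subset D_{k+1}$ meets $D^{k+2}$ trivially, we have $\sigma(a)\le a+1$ for all $a$. So $\sigma$ is a product of cycles $(a,a+1,\dots,a')$ on disjoint intervals. Such a cycle has $a'-a$ inversions, and the total is $N$.
\end{proof}

Let $x=x_\pi$ be good. At each place $v$, we apply this to $D_{\mathrm{cris}}(r_\pi)$, with its Hodge flag and a basis of Frobenius eigenvectors. We obtain spaces $\mathfrak t_{w_v}\subset\mathfrak b_v$. A pair $w=(w_v)$ of orderings is called a \emph{refinement} of $x$.

The tangent space $T_xR$ is $H^1(\mathcal O_F[1/2],\ad r_\pi)$. Consider the maps
\[
\theta_v\colon H^1(F_v,\ad r_\pi)\longrightarrow H^1(F_v,\ad r_\pi\otimes B^+_{\mathrm{dR}})\cong\mathfrak b_v .
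\]
The kernel of $\theta_v$ is $H^1_g$, and this equals $H^1_f$ because no ratio $\alpha_i/\alpha_j$ is $2$; see \cite[Section~3]{BK}. Theorem~\ref{thm-NT} therefore gives an injection
\begin{equation}\label{eq-theta}
\theta\colon T_xR\hookrightarrow\bigoplus_v\mathfrak b_v ,\qquad\text{where }\dim\bigoplus_v\mathfrak b_v=N(N+1).
\end{equation}

\subsection{The eigenvariety}
We collect the known facts that we need in one statement.

\begin{prop}\label{prop-eig}
There is a reduced rigid space $\Ee$ of pure dimension $2N$ with a morphism to the rigid generic fibre of $R$. For every good point $x$ and every refinement $w$ of it, there is a point $z\in\Ee$ above $x$ such that
\begin{enumerate}
\item the points lying above good points are Zariski dense in a neighbourhood of $z$;
\item the map $T_z\Ee\to T_xR$ is injective, and $\theta$ sends its image into $\bigoplus_v\mathfrak t_{w_v}$.
\end{enumerate}
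\end{prop}

\begin{proof}
Since $N[F:\Q]/2$ is even, there is a unitary group in $N$ variables for $E/F$ that is compact at infinity and quasi-split at all finite places. Let $\Ee$ be the residually trivial part of its eigenvariety, with hyperspecial level away from $2$; see \cite{Che04} and \cite[Section~2]{NT21}. It is reduced of pure dimension $2N$. It embeds in the product of the generic fibre of $R$ with the space of characters $(\delta_{v,i})$ of $\prod_v(\Q_2^\times)^N$. By Labesse's theorem \cite{Lab}, $\pi$ descends to this group and level, so $(x,w)$ defines a classical point $z$.

Classical points of sufficiently regular dominant algebraic weight accumulate at $z$. Their Frobenius eigenvalues have widely separated valuations, so they are unramified above $2$ and satisfy the second condition for goodness. The first condition holds near $z$ by openness. In particular, the Galois representations of these points are irreducible, so their base changes to $\GL_N$ are cuspidal. This gives (1).

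Near $z$, restriction to $v$ maps $\Ee$ to the trianguline variety, after a choice of framing. Its completed local rings are described in \cite[Sections~3.3--3.7]{BHS}; see also \cite[Section~3]{HS}. The description gives the following for a tangent vector $(\tilde r,\tilde\delta)$ at $z$. The module $D_{\mathrm{rig}}(\tilde r_v)[1/t]$ has a filtration lifting the one defined by $w_v$, with graded pieces given by the characters $\tilde\delta_{v,i}$. This filtration and these characters are determined by $\tilde r_v$, which proves the injectivity. Furthermore, $\theta_v(\tilde r)$ preserves the flag of $w_v$ and acts on its $i$th graded piece by the derivative of the weight of $\tilde\delta_{v,i}$. These weights are the Sen weights of $\tilde r_v$, listed in the order of the Hodge flag because $z$ has dominant weight. So $\theta_v(\tilde r)$ acts by the same scalar on $D^i/D^{i+1}$. This gives (2).
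\end{proof}

Let $\mathfrak a\subset R$ be the intersection of the kernels of all good points.

\begin{prop}\label{prop-fern}
If $x$ is good, then $\mathfrak a$ maps to zero in the local ring $R_x$.
\end{prop}

\begin{proof}
Put $Z=\operatorname{Spec}\,(R/\mathfrak a)[1/2]$, and let $y$ be any good point. Take a refinement $w$ of $y$ with $\dim\mathfrak t_{w_v}=N$ at both places, and let $z\in\Ee$ be the corresponding point. By Proposition~\ref{prop-eig}(1), the ideal $\mathfrak a$ vanishes near $z$, so $T_z\Ee$ maps into $T_yZ$. As $\dim T_z\Ee\ge2N$, part (2) shows that $\theta(T_yZ)$ contains $\bigoplus_v\mathfrak t_{w_v}$. By Lemma~\ref{lem-flags} and \eqref{eq-theta},
\[
\dim T_yZ=\dim T_yR=N(N+1).
\]
The scheme $Z$ is reduced and excellent, and the good points are dense in it. So every irreducible component contains a good point at which $Z$ is regular, and thus has dimension $N(N+1)$ at each of its closed points. The quotient $(R/\mathfrak a)_x$ therefore has dimension equal to the embedding dimension of $R_x$. It follows that $R_x$ is regular and equal to this quotient.
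\end{proof}

\section{Automorphy of the cohomology of $\Mmb_{g,n}$ for $g\le4$}

Let $S[12]=H^{11}(\Mmb_{1,11}\otimes\Qb,\Q_2)$ be the Galois representation of the cusp form $\Delta$. It is symplectic of weight $11$, and it factors through $\Gg$.

\begin{prop}\label{prop-aut}
Every non-zero symplectic representation $V$ of $\Gg$ of odd weight is $2$-adically automorphic of level one over $E$.
\end{prop}

\begin{proof}
Put $N=\dim V$. After a Tate twist, we may assume that $V$ has weight $N-1$. We are also free to enlarge $L$. The representation
\[
V_0=\bigl(\Sym^{N-1}S[12]\bigr)\bigl(5(N-1)\bigr)
\]
of $\Gg$ is symplectic of the same dimension and weight.

We claim that $V_0$ defines a good point $x_0$. All symmetric powers of $\Delta$ are automorphic by \cite{NT21}. The image of $\Gal(\Qb/E(\mu_{2^\infty}))$ acting on $S[12]$ is open in $\SL_2(\Z_2)$; see \cite{Ser}. This gives the first condition for goodness. It also shows that two quadratic base changes \cite{AC} preserve cuspidality, so they produce $\pi\in\Pi_N$ with $r_\pi=V_0|_{\Gal(\Qb/E)}$. Since $\tau(2)=-24$, the Frobenius slopes of $S[12]$ at $2$ are $3$ and $8$. So the valuation of each ratio $\alpha_i/\alpha_j$ is a non-zero multiple of $5$, which gives the second condition.

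Let $\rho\colon\Gg\to\GSp_N(A)$ be the family of Proposition~\ref{prop-family}. Its restriction to $\Gal(\Qb/E)$ is residually trivial and satisfies \eqref{eq-pol}, so it defines a homomorphism $R\to A$. Both $x_0$ and the point $x_V\colon R\to O$ of $V$ factor through it. By Proposition~\ref{prop-fern}, there is $b\in R$ with $x_0(b)\ne0$ and $b\mathfrak a=0$. The image of $b$ in the domain $A$ is non-zero. Hence $\mathfrak a$ maps to zero in $A$, and $x_V(\mathfrak a)=0$.

For $r\ge1$, the kernel of $R\to O/2^r$ is thus an open ideal containing $\mathfrak a$. Since $R$ is compact, it contains the intersection of the kernels of finitely many good points $x_{\pi_1},\dots,x_{\pi_t}$. So $R\to O/2^r$ factors through the image of $R$ in $\Qb_2^{\,t}$. Restricting to $\mathbb T(\pi_1,\dots,\pi_t)$ gives the required homomorphism.
\end{proof}

Write $H^k_!$ for the image of $H^k_c$ in $H^k$.

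\begin{thm}\label{thm-main}
Let $g\le4$, and let $n$ be arbitrary. Each of the following Galois representations, if non-zero, is $2$-adically automorphic of level one over $E$:
\begin{enumerate}
\item $H^k(\Mmb_{g,n}\otimes\Qb,\Q_2)$ for $k$ odd;
\item $H^k(\Mmb_{g,n}\otimes\Qb,\Q_2)\otimes S[12]$ for $k$ even;
\item $H^6_!(\Mm_3\otimes\Qb,\Vla)$ for $|\lambda|$ odd, and $H^9_!(\Mm_4\otimes\Qb,\Vla)$ for $|\lambda|$ even.
\end{enumerate}
\end{thm}

\begin{proof}
All of them factor through $\Gg$ by Theorem~\ref{thm-pro2}. Poincar\'e duality and hard Lefschetz give a perfect $(-1)^k$-symmetric pairing on $H^k(\Mmb_{g,n}\otimes\Qb,\Q_2)$ with values in $\Ll^k$. Likewise, with $w=3g-3+|\lambda|$, Poincar\'e duality gives a perfect $(-1)^w$-symmetric pairing on $H^{3g-3}_!(\Mm_g\otimes\Qb,\Vla)$ with values in $\Ll^w$. So each representation in the list is symplectic of odd weight, and Proposition~\ref{prop-aut} applies.
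\end{proof}

\begin{exa}
The first Teichm\"uller motives are expected in $H^6_!(\Mm_3\otimes\Qb,\Vla)$ for $\lambda=(11,3,3)$ and $\lambda=(7,7,3)$; see \cite{CFvdG,BF}. Theorem~\ref{thm-main} applies to these two groups, and Proposition~\ref{prop-aut} applies to each of their symplectic subquotients. For every odd prime $p$, the characteristic polynomial of $F_p$ on them is a power of $T-1$ modulo $2$. We do not obtain their conjectured identification with particular cusp forms of motivic weight $23$.
\end{exa}

\begin{rmk}
Theorem~\ref{thm-main} makes no assumption on Hodge numbers. A representation with a repeated Hodge--Tate weight cannot equal any single $r_\pi$ with $\pi\in\Pi_N$, and for such a representation the weights of the $\pi_i$ in Definition~\ref{dfn-aut} necessarily grow with $r$. Note also that restriction to $E$ does not change the Galois image, because $2$ splits in $E$ and Lemma~\ref{lem-G} applies.
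\end{rmk}

\begin{rmk}
The bound $g\le4$ is used only in Proposition~\ref{prop-g4}. For $g=5$, Theorem~\ref{thm-crit} would require control of curves with up to $15$ points, and these no longer impose independent conditions on the quadrics through the canonical curve.
\end{rmk}

\end{document}
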